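\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pt}{\partial_\theta}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\bL}{\mathbf L}
\newcommand{\bX}{\mathbf X}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt}
\title{Nonunique Conical Blow-ups for an Analytic\\[3pt] Isotropic One-Phase Problem}
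\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We study minimizers of $\int F(|\nabla u|)+\one_{\{u>0\}}$. When $F$ is
quadratic, a blow-up that is a cone with an isolated singularity is the
only blow-up at its point. In every sufficiently large dimension we show
that this uniqueness theorem fails for a real analytic, uniformly convex
$F$, which can be arbitrarily $C^1$ close to a quadratic. All blow-ups of
our minimizer at the origin are minimizing cones with an isolated
singularity, and they fill a circle of rotations. The free boundary turns
through an angle of order $|\log r|^{1/2}$ between the scales $1$ and $r$.
We modify $F$ in two thin layers. The first makes the cubic harmonics
neutral at an axially symmetric cone. The second controls the reduced
equation on these harmonics. We compute a nonzero torque, couple it to a
slowly decaying mode, and prove minimality by a Hardy inequality.
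\end{abstract}

\section{The question and the main result}\label{sec:intro}

A basic question about a singular point is whether its tangent cone is
unique. For cones with an isolated singularity, the classical positive
answers use analyticity of the energy, and the classical counterexample
gives it up. We construct an analytic, rotation-invariant free boundary
problem for which the answer is negative.

For a convex function $F$ with $F(0)=F'(0)=0$, let
\begin{equation}\label{eq:model}
 J_F(u;\mathcal O)=\int_{\mathcal O}F(|\nabla u|)+\one_{\{u>0\}}\dd x,
 \qquad \mathcal O\subset\R^n .
\end{equation}
This is the quasilinear one-phase functional of Alt, Caffarelli, and
Friedman \cite{ACF}. A \emph{minimizer} in $\mathcal O$ is a nonnegative
$H^1$ function that minimizes $J_F$ among nonnegative functions with the
same boundary values. Its free boundary is $\partial\{u>0\}$. A
\emph{blow-up} at the origin is a locally uniform limit of
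$u_r(x)=u(rx)/r$ along a sequence $r\to0$. A \emph{regular cone} is a
nonzero function, homogeneous of degree one, that minimizes in every ball
and whose free boundary is smooth away from the origin. We write $R_\theta$
for the rotation by the angle $\theta$ in the $(x_1,x_2)$ plane.

\begin{theorem}[Every blow-up is a regular cone, and there is a circle of them]
\label{thm:main}
There exists $n_0$ such that, for all $n\ge n_0$ and $\delta\in(0,1)$,
there are functions $F,W,u$ and constants $c,C>0$ with the following
properties.
\begin{enumerate}
\item The function $F$ is even and real analytic on $\R$, and
\[
 F(0)=0,\qquad |F'(s)-s|\le\delta|s|,\qquad 1-\delta\le F''(s)\le C .
\]
\item The function $W$ is a regular cone for $J_F$ in $\R^n$. The cones
$W\circ R_\theta$, $0\le\theta<2\pi$, are distinct, and their free
boundaries do not all coincide.
\item The function $u$ is a minimizer in $B_1$, and its free boundary is
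smooth away from the origin. There is a continuous function $\theta(r)$
such that, for small $r$,
\begin{equation}\label{eq:main}
 \norm{u_r-W\circ R_{\theta(r)}}_{L^\infty(B_1)}\le C|\log r|^{-1/2},
 \qquad c|\log r|^{1/2}\le|\theta(r)|\le C|\log r|^{1/2}.
\end{equation}
\item The blow-ups of $u$ at the origin are exactly the cones
$W\circ R_\theta$.
\end{enumerate}
\end{theorem}

The integrand depends on $n$ and $\delta$. It is close to $s^2/2$ in $C^1$,
but its second derivative is large on a short interval. We do not compute
$n_0$, and the theorem says nothing about a prescribed integrand such as
$s^p$.

\paragraph{Relation to earlier work.}
For the quadratic functional of Alt and Caffarelli \cite{AC}, Weiss
\cite{Weiss} proved that blow-ups are homogeneous. De Silva and Jerison
\cite{DJ} proved that the axially symmetric cone minimizes in $\R^7$.
Engelstein, Spolaor, and Velichkov \cite{ESV} proved that if one blow-up is
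a regular cone, then it is the only blow-up; see also Carducci and
Velichkov \cite{CV}. Theorem~\ref{thm:main} shows that this result does not
extend to \eqref{eq:model}, even if all blow-ups are assumed to be regular
cones. For quasilinear energies, De Rosa, Neumayer, and Yu \cite{DNY} bound
the dimension of the singular set and show that no Weiss-type formula holds
in their general class.

The model for these uniqueness results is Simon's theorem \cite{Simon} for
analytic energies. White \cite{White} constructed nonunique tangent maps
for harmonic maps into a smooth, nonanalytic target. Allen and Kriventsov
\cite{AK} constructed a slowly spiraling interface between two harmonic
phases, without a free boundary condition. We know of no earlier example
of a nonunique regular cone for an analytic, rotation-invariant integrand.

Three ideas in the proof have earlier sources. Liu and Zhang \cite{LZ} keep
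a linearized operator with a cubic harmonic kernel fixed, and change a
radial coefficient in a thin layer to prescribe the reduced energy. We use
this device in Section~\ref{sec:reduction}. The drift of a solution along
its group orbit, once reflection symmetry is lost, is classical in
equivariant dynamics \cite{Field,Krupa}. Solutions with logarithmic decay
along a degenerate direction go back to Adams and Simon \cite{AS}.

\paragraph{Outline of the proof.}
In the variable $\tau=-\log|x|$, cones are equilibria of an elliptic
equation on a cylinder. We first change $F$ so that the cubic harmonics are
neutral at an axially symmetric cone. A much thinner second change produces
a nearby cone $W$ with a reflection symmetry. An odd mode $\alpha$ at $W$
obeys $\alpha'\approx-c\alpha^3$ and turns the cone at a speed proportional
to $\alpha$. Thus $\alpha$ tends to zero, but its integral diverges. The
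main calculation shows that the constant of proportionality can be made
nonzero. In large dimension, every solution close to the axially symmetric
cone is a minimizer.

\section{Linear data and a cubic kernel}\label{sec:linear}

\subsection{The equation on a cylinder}
Write $F(s)=f(s^2/2)$ and $m=f'$. Until the last step we put a constant
$\Lambda>0$ in front of $\one_{\{u>0\}}$. With $\sigma=|\nabla u|^2/2$, the
Euler--Lagrange equations are
\begin{equation}\label{eq:EL}
 \dv(m(\sigma)\nabla u)=0\ \text{ in }\{u>0\},\qquad
 \sigma=\sigma_*\ \text{ on }\partial\{u>0\},
\end{equation}
where $\Lambda=2\sigma_*m(\sigma_*)-f(\sigma_*)$. We prescribe $\sigma_*$
and define $\Lambda$ by this formula.

Use the coordinates $x=r(y\cos\ph,\sin\ph)$ with $y\in S=\mathbb S^{n-2}$,
and put $\rho=\cos^{n-2}\ph$. For $u=rw(\tau,\ph,y)$, $\tau=-\log r$, and
$\cD=1-\partial_\tau$, the equation becomes
\begin{equation}\label{eq:cyl}
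 \dv(m(\sigma)\nabla w)+(n-2+\cD)\big(m(\sigma)\cD w\big)=0,\qquad
 \sigma=\tfrac12\big(|\nabla w|^2+(\cD w)^2\big).
\end{equation}
Here $\nabla$ and $\dv$ act on $\mathbb S^{n-1}$. Outside
Section~\ref{sec:minimality}, all functions of $(\ph,y)$ are even in $\ph$
and invariant under the group $O(n-3)$ acting on $(y_3,\dots,y_{n-1})$.
Let $\Pi_j$ be the projection onto the harmonics of degree $j$ on $S$, with
eigenvalue $\lambda_j=j(j+n-3)$. Let $V$ be the space of invariant
harmonics of degree three, with the $L^2(S)$ inner product. We write $\pt$
for the generator of $R_\theta$.

\subsection{The harmonic cone}
Let $U_0$ solve $(\rho U_0')'+(n-1)\rho U_0=0$ with $U_0(0)=1$ and
$U_0'(0)=0$. Let $\ph_0$ be its first positive zero, and put
$H=(n-2)\tan\ph_0$. Define $B_\lambda$ and $K(\lambda)$ by
\begin{equation}\label{eq:B}
 \begin{gathered}
 \rho^{-1}(\rho B_\lambda')'+(n-1-\lambda\sec^2\ph)B_\lambda=0,\qquad
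 B_\lambda(\ph_0)=1,\quad B_\lambda'(\ph_0)=H,\\
 K(\lambda)=-B_\lambda'(0)/B_\lambda(0).
 \end{gathered}
\end{equation}

\begin{lemma}[Linear data of the harmonic cone]\label{lem:harmonic}
The following statements hold for large $n$.
\begin{enumerate}
\item On $(0,\ph_0]$ we have $U_0'<0$ and $U_0+U_0''<0$. As $n\to\infty$,
$U_0(t/\sqrt n)$ converges in $C^2_{\rm loc}$ to a function $\mathcal U$
with a simple first zero $t_0\in(1,\sqrt2)$.
\item For $\lambda\ge\lambda_2$ we have $B_\lambda>0$, the function $K$ is
positive and strictly increasing, and
$\Theta(\lambda)=(\lambda-\lambda_3)/(K(\lambda)-K(\lambda_3))$ is strictly
concave.
\item We have $B_{\lambda_1}(0)=0$, $B_0(0)\ne0$, and $K(0)>K(\lambda_3)$.
\end{enumerate}
\end{lemma}
\begin{proof}
While $U_0>0$, the equation gives $U_0'<0$ and
$U_0+U_0''=-(n-2)(U_0-U_0'\tan\ph)<0$. In the variable $t=\sqrt n\,\ph$ it
tends to $\mathcal U''-t\,\mathcal U'+\mathcal U=0$. The solution has
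$\mathcal U''=-\exp(t^2/2)$, so $\mathcal U(1)>0>\mathcal U(\sqrt2)$. This
proves (1).

The quadratic form of \eqref{eq:B} is
\[
 \mathfrak q_\lambda(b)=\int_0^{\ph_0}\rho\big(b'^2+(\lambda\sec^2\ph-n+1)b^2\big)\dd\ph
 -H\rho(\ph_0)b(\ph_0)^2 .
\]
The horizontal derivatives of $rU_0$ have the positive profile
$b=U_0\cos\ph-U_0'\sin\ph$. It satisfies
$(\rho b')'=\lambda_1\rho\,b\sec^2\ph$, $b'(0)=0$, and
$b'(\ph_0)=Hb(\ph_0)$. So
$\int\rho(b'^2+\lambda_1b^2\sec^2\ph)\ge H\rho(\ph_0)b(\ph_0)^2$ for every
$b$. Since $\lambda_2-\lambda_1=n$, the form $\mathfrak q_\lambda$ is
positive definite for $\lambda\ge\lambda_2$. Hence $K(\lambda)$ is its
minimum under the constraint $b(0)=1$, attained at the positive function
$\tilde B_\lambda=B_\lambda/B_\lambda(0)$.

Work in $L^2(\rho\sec^2\ph\dd\ph)$. Let $\nu_i>0$ be the eigenvalues of
$\mathfrak q_{\lambda_2}$ on $\{b(0)=0\}$, and let $c_i$ be the
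coefficients of $\tilde B_{\lambda_3}$ in an orthonormal eigenbasis. For
$\psi(0)=0$ we have
$\mathfrak q_\lambda(\tilde B_\lambda-\tilde B_{\lambda_3},\psi)
=-(\lambda-\lambda_3)\ip{\tilde B_{\lambda_3}}\psi$. Green's identity then
gives
\[
 \frac1{\Theta(\lambda)}=\ip{\tilde B_{\lambda_3}}{\tilde B_\lambda}
 =\sum_ic_i^2\,\frac{\nu_i+\lambda_3-\lambda_2}{\nu_i+\lambda-\lambda_2}
 =:\Sigma(\lambda).
\]
Infinitely many $c_i$ are nonzero because $\tilde B_{\lambda_3}(0)\ne0$.
The Cauchy--Schwarz inequality gives $2\Sigma'^2<\Sigma\Sigma''$, which is
$\Theta''<0$. This proves (2).

Rotations that move the $x_n$ axis show that $B_{\lambda_1}$ is a multiple
of $U_0'$. Put $I=-\mathcal U'(t_0)=\int_0^{t_0}\exp(t^2/2)\dd t$. As
$n\to\infty$, $B_0$ tends to a multiple of $\mathcal U-tI/(t_0^2-1)$. So
$K(0)/\sqrt n\to I/(t_0^2-1)>I$. Testing $\mathfrak q_{\lambda_3}$ with
$\exp(n\ph^2/2)$ gives
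\[
 \limsup_{n\to\infty}\frac{K(\lambda_3)}{\sqrt n}
 \le\int_0^{t_0}(t^2+2)\exp(t^2/2)\dd t-t_0\exp(t_0^2/2)=I.\qedhere
\]
\end{proof}

\subsection{Making degree three neutral}
Fix such an $n$ and put $c_n=(n-1)(n-2)$. Choose a smooth nondecreasing
function $\chi$ that vanishes on $(-\infty,1]$, is constant on
$[2,\infty)$, and satisfies $\int\chi'(t)t^{-1}\dd t=c_n$. For $A>0$ and
small $\kappa>0$, define $\mu$ and $U$ by
\[
 \mu(\ph)=1+A\kappa\chi(|\ph|/\kappa),\qquad
 (\rho\mu U')'+(n-1)\rho\mu U=0,\qquad U(0)=1,\quad U'(0)=0 .
\]
Since $\mu'U'=O(\kappa)$, we have $U\to U_0$ in $C^2$ as $\kappa\to0$. From
now on $\ph_0$ is the first zero of $U$, and $H=(n-2)\tan\ph_0$. The
function $\sigma_0=(U^2+U'^2)/2$ has derivative $U'(U+U'')>0$ on
$(0,\ph_0]$. So the formula
\[
 m_\kappa(\sigma_0(\ph))=\mu(\ph)
\]
defines a smooth nondecreasing function. It equals $1$ below
$\sigma_0(\kappa)$, and we extend it as a constant above
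$\sigma_0(2\kappa)$. The function $rU$ on $\{|\ph|<\ph_0\}$ solves
\eqref{eq:EL} with $m=m_\kappa$ and $\sigma_*=\sigma_0(\ph_0)$.

Put $m_1=m_\kappa'(\sigma_0)=\mu'/\sigma_0'$ and $m_2=m_\kappa''(\sigma_0)$.
They vanish outside the layer $\kappa\le|\ph|\le2\kappa$. In the layer,
$U+U''=-(n-2)+O(\kappa)$ and $\sigma_0'=c_n\ph(1+O(\kappa))$. Therefore
\begin{equation}\label{eq:m1}
 m_1=O(\kappa^{-1}),\qquad m_1'=O(\kappa^{-2}),\qquad
 \int_0^{\ph_0}m_1\dd\ph=A+O(\kappa).
\end{equation}

To fix the domain, choose a smooth odd function $\eta(\ph)$ that vanishes
for $|\ph|\le\ph_0/2$ and equals $-1/U'$ near $\pm\ph_0$. A small function
$z$ on the band $\{|\ph|\le\ph_0\}$ determines $w$ by
\begin{equation}\label{eq:flatten}
 w(\tau,\ph+\eta z,y)=U+(1+\eta U')z .
\end{equation}
Then $w$ is positive in the deformed band and vanishes on its boundary.
Also $w=U+z$ for $|\ph|\le\ph_0/2$. Let $\cP[z]$ be the pair formed by the
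left side of \eqref{eq:cyl} and the boundary value of $\sigma-\sigma_*$,
both pulled back to the fixed band. For $m=m_\kappa$ its linearization at
zero is $\bL z=\big(Lz,\,U'(z_\ph-Hz)|_{\ph_0}\big)$, where
\begin{gather}
 Lz=\rho^{-1}\partial_\ph\big(\rho(pz_\ph+q\cD z)\big)
 +(n-2+\cD)(qz_\ph+d\,\cD z)+\mu\sec^2\ph\,\Delta_Sz,\label{eq:L}\\
 p=\mu+m_1U'^2,\qquad q=m_1UU',\qquad d=\mu+m_1U^2 .\notag
\end{gather}
On $\tau$-independent functions, $\bL$ is symmetric for the weight
$\rho e$, where
\[
 e(\ph)=\exp\Big(n\int_0^\ph q/p\Big).
\]
In the layer $q=O(1)$, and $p,e=1+O(\kappa)$. A number $\gamma$ is an
\emph{exponent} if $\bL z=0$ has a nonzero solution
$z=r^{\gamma-1}b(\ph,y)$.

\begin{lemma}[The neutral modes]\label{lem:kernel}
For small $\kappa$ there is $A=A_\kappa\to K(\lambda_3)/(n-1)$ such that
$1$ is the only exponent with real part $1$. The corresponding solutions
are $a(\ph)v(y)$ with $v\in V$, where $a>0$ and $a(0)=1$. There are no
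Jordan chains at this exponent.
\end{lemma}
\begin{proof}
The substitution $b=e^{-\gamma/n}\tilde b$ turns the equation in degree $j$
into
\[
 (\tilde\rho\,p\,\tilde b')'+\tilde\rho\big[\gamma(\gamma+n-2)(d-q^2/p)
 -\lambda_j\mu\sec^2\ph\big]\tilde b=0,\qquad \tilde\rho=\rho\,e^{(n-2)/n},
\]
with the same boundary conditions. Since $d-q^2/p>0$, this is a
Sturm--Liouville problem with eigenvalue $\gamma(\gamma+n-2)$. So this
number is real, which forces $\gamma=1$ when $\operatorname{Re}\gamma=1$.
Its derivative at $\gamma=1$ is nonzero, so there are no Jordan chains.

Take $\gamma=1$, and solve the equation in degree $j$ from $\ph_0$ with
$b=1$ and $b'=H$. Write it as a first-order system for $b$ and $pb'+qb$.
By \eqref{eq:m1}, $b\to B_{\lambda_j}$ uniformly as $\kappa\to0$. Across
the layer, in the direction of increasing $\ph$, the second unknown changes
by $-(n-1)Ab(0)+o(1)$. Hence
\begin{equation}\label{eq:defect}
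 b'(0)\longrightarrow B_{\lambda_j}'(0)+(n-1)AB_{\lambda_j}(0),
\end{equation}
locally uniformly in $A$. An even solution exists exactly when $b'(0)=0$.
For $j=3$ the limit changes sign at $A=K(\lambda_3)/(n-1)$, and the
intermediate value theorem gives $A_\kappa$ and a positive solution $a$.
At this value of $A$ the limit is nonzero for $j=0,1,2$, by
Lemma~\ref{lem:harmonic}. Since $a>0$, the quadratic form of $-\bL$ is
nonnegative in degree three. It is therefore positive in all higher
degrees.
\end{proof}

For $Q(\tau)\in V$ and a function $\hat z$ on the cylinder, define
\[
 \cB(Q,\hat z)=\bL\big(a\textstyle\int Q\dd\tau+\hat z\big).
\]
The constant of integration does not matter. For constant $Q$,
\begin{equation}\label{eq:k}
 \begin{gathered}
 \cB(Q,0)=-(kQ,0),\qquad k=\rho^{-1}(\rho qa)'+qa'+n\,d\,a,\\
 \int\rho\,e\,a\,k\dd\ph=n\int\rho\,e\,(d-q^2/p)a^2\dd\ph>0 .
 \end{gathered}
\end{equation}
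Put $\Pi z=\Pi_3(z|_{\ph=0})$. We measure $Q$ in $C^{1,1/2}$, $z$ in
$C^{2,1/2}$, and values of $\cP$ in $C^{1/2}\times C^{1,1/2}$. The symbol
$\norm\cdot_\tau$ denotes these norms on $[\tau-1,\tau+1]$.

\begin{lemma}[A right inverse on the cylinder]\label{lem:inverse}
The operator $\cB$ has a linear right inverse $\mathcal S$ on bounded data
such that, for some $\nu>0$,
\[
 \norm{\mathcal Sg}_\tau\le C\sup_{\tau'}\exp(-\nu|\tau-\tau'|)\norm g_{\tau'} .
\]
On bounded sets it is continuous for locally uniform convergence.
\end{lemma}
\begin{proof}
We use two standard facts about $\tau$-independent elliptic boundary
problems on a cylinder \cite[Chapter~5]{KMR}. The problem is uniquely
solvable in an exponentially weighted space whose weight line contains no
exponent. The solutions for two such weights differ by a combination of the
modes between the two lines. Local Schauder estimates transfer these
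statements to H\"older norms.

Split $g$ by a partition of unity into pieces $g_i$ supported in
$|\tau-i|\le1$. By Lemma~\ref{lem:kernel}, $\bL z_i=g_i$ has a unique
solution that decays exponentially as $\tau-i\to-\infty$ and converges
exponentially to an element of $aV$ as $\tau-i\to\infty$, at a small fixed
rate. The pair $(\partial_\tau\Pi z_i,\,z_i-a\Pi z_i)$ decays exponentially
on both sides. Let $\mathcal Sg$ be the sum of these pairs. Continuity
follows from compactness and the uniqueness of each $z_i$.
\end{proof}

\section{Exact reduction and torque control}\label{sec:reduction}

Fix $\kappa$ so small that Lemma~\ref{lem:kernel} and
Appendix~\ref{app:cubic} apply. In
Sections~\ref{sec:reduction}--\ref{sec:slow}, constants may depend on $n$
and $\kappa$, but not on the small parameter $\eps$.

\subsection{A second layer at the least value of the gradient}
The function $\sigma_0$ has its minimum $1/2$ at the equator, where
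$\sigma_0=\frac12+\frac12c_n\ph^2+O(\ph^4)$. For $g\in C_c^\infty(\R)$, put
\begin{equation}\label{eq:layer}
 m=m_\kappa+M,\qquad M(\sigma)=\eps^{5/2}g\Big(\frac{\sigma-1/2}\eps\Big),
 \qquad G(t)=(\mathcal Ag)(t)=\int_\R g\big(t+\tfrac12c_ns^2\big)\dd s .
\end{equation}
We let $g$ range over a bounded subset of a fixed finite-dimensional space.
On any bounded interval, every smooth function has the form $\mathcal Ag$.
Indeed, $\mathcal A^2g(t)=(2\pi/c_n)\int_t^\infty g$. So for
$G\in C_c^\infty$ we can take $g=-(c_n/2\pi)\mathcal AG'$ and cut it off to
the left of the interval.

For a $\tau$-independent $z$ and $\omega\in\R$, let $\cP(z,\omega)$ be the
expression $\cP[z]$ with $\partial_\tau$ replaced by $\omega\pt$. It is the
value of $\cP$ on the rotating profile $z\circ R_{\omega\tau}$ at $\tau=0$.

\begin{lemma}[Reduction for rotating profiles]\label{lem:reduction}
Let $v\in V$ and $\tilde\omega\in\R$ range over bounded sets. For small
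$\eps$, the system
\begin{equation}\label{eq:static}
 \cP(z,\eps^2\tilde\omega)=(kQ,0),\qquad \Pi z=\eps v
\end{equation}
has a unique solution $(z,Q)$ of size $O(\eps)$. It is smooth in
$(v,\tilde\omega,g)$. It is equivariant under $R_\theta$ and under the
reflection in $x_2$, which reverses $\tilde\omega$. With any fixed number
of derivatives in these parameters,
\begin{equation}\label{eq:reduced}
 \begin{gathered}
 z=\eps av+O(\eps^2),\qquad
 \eps^{-3}Q\longrightarrow \mathbf r(v)-\tilde\omega\,\pt v,\\
 \mathbf r(v)=\mathbf r_3(v)+c_1\Pi_3G(v).
 \end{gathered}
\end{equation}
Here $c_1>0$, and $\mathbf r_3$ is an equivariant cubic map independent of
$g$.
\end{lemma}
\begin{proof}
The linear map $(z,Q)\mapsto(\bL z-(kQ,0),\Pi z)$ is Fredholm of index
zero. If it vanishes, pairing with $\rho eaV$ and using \eqref{eq:k} gives
$Q=0$. Then $z\in aV$ and $\Pi z=0$, so $z=0$. Call this isomorphism
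$\mathcal L$.

Let $\cM$ be the contribution of $M$ to $\cP$. Suppose $z=O(\eps)$, and put
$\vartheta=(\sigma-\frac12)/\eps$. Then $g(\vartheta)$ is supported in a
strip $|\ph|\le C\sqrt\eps$, and
\[
 \cM=\eps^{5/2}\Big[g(\vartheta)\big(\Delta w+(n-2+\cD)\cD w\big)
 +g'(\vartheta)\,\eps^{-1}\big(\nabla\sigma\cdot\nabla w-\sigma_\tau\cD w\big)\Big].
\]
The function $\vartheta$ is $(\sigma_0-\frac12)/\eps$ plus a term that is
bounded in $C^{1/2}$. The factor after $g'(\vartheta)$ is
$\sigma_0'U'/\eps$ plus such a term. In the strip, these two explicit
functions are bounded and have $C^{1/2}$ seminorm $O(\eps^{-1/4})$.
Therefore $\cM=O(\eps^{9/4})$ in $C^{1/2}$. The same bound holds for all
derivatives of $\cM$ with respect to the second-order jet of $z/\eps$. In
particular,
\begin{equation}\label{eq:coefficients}
 \text{at jets of size $O(\eps)$, the coefficients of $D\cP-\bL$ are $O(\eps)$}
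\end{equation}
in the H\"older norms of the data. This also holds for $\tau$-dependent
$z$. The contraction principle now solves \eqref{eq:static} and gives
$z=\eps av+O(\eps^2)$. Differentiating the equation gives the same bound
for parameter derivatives. Uniqueness gives equivariance.

Let $(z^0,Q^0)$ be the solution for $g=0$. It is smooth in
$(\eps v,\omega)$, where $\omega=\eps^2\tilde\omega$. The symmetry
$y\mapsto-y$ makes $Q^0$ odd in $v$. By \eqref{eq:k},
$Q^0=\eps^3\mathbf r_3(v)-\eps\omega\,\pt v+O(\eps^5)$. By
\eqref{eq:coefficients},
\begin{equation}\label{eq:difference}
 (z-z^0,\,Q-Q^0)=-\mathcal L^{-1}(\cM,0)+O(\eps^{13/4}),\qquad
 z-z^0=O(\eps^{9/4}).
\end{equation}
In the strip put $\ph=\sqrt\eps\,s$. Then
$\vartheta=v+\frac12c_ns^2+O(\sqrt\eps)$ and $\nabla w=O(\sqrt\eps)$.
Integrating the divergence form of $\cM$ against a $C^1$ test function
gives
\begin{equation}\label{eq:delta}
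 \eps^{-3}\cM\longrightarrow(n-1)\,G(v)\,\delta_{\{\ph=0\}} .
\end{equation}
The same computation applies after differentiation in the parameters.
Pairing \eqref{eq:difference} with $\rho eaV$ gives \eqref{eq:reduced} with
$c_1=(n-1)/\int\rho eak$.
\end{proof}

\subsection{A torque invisible at leading order}
An even function $G$ does not contribute to $\mathbf r$, because $v$ is odd
on $S$. It acts at the next order, and we detect it by an exact identity.

\begin{lemma}[The torque]\label{lem:torque}
Take $\tilde\omega=0$. There are smooth functions $T(v;g)\in\R$ and
$\Xi(v;g)\in V$, and a constant $c_2\ne0$, such that $T=\ip Q\Xi$ and
\begin{equation}\label{eq:torque}
 T(v;g)-T(v;0)=\eps^5\Big(c_2\int_SG(v)\,\pt\Pi_2(v^2)+o(1)\Big)
\end{equation}
in $C^1$ with respect to $v$.
\end{lemma}
\begin{proof}
Multiply the left side of \eqref{eq:cyl} by $e\,\pt w$, integrate over
$\{w>0\}$, and call the result $T$. By \eqref{eq:static} it has the form
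$\ip Q\Xi$. Integrate by parts and use
$m\nabla w\cdot\nabla\pt w=\pt f(\sigma)-mw\,\pt w$. On the boundary, $w=0$
and $\sigma=\sigma_*$. So each boundary term is a constant times the flux
of $e$ times the rotation field. This field is divergence free, and the
flux is zero. We obtain
\[
 T=n\int e\,m(\sigma)\big(w-\tfrac qpw_\ph\big)\pt w .
\]
Subtract $n\int e\mu w\,\pt w$, which vanishes. Then $T=T_1(z)+T_2$, where
\begin{equation}\label{eq:T1}
 T_1(z)=n\int e\Big[(m_\kappa(\sigma)-\mu)\big(w-\tfrac qpw_\ph\big)
 -\tfrac qp\mu w_\ph\Big]\pt z,\qquad T_2=n\int M(\sigma)w\,\pt w .
\end{equation}
Both integrands are supported where $w=U+z$.

We first show that $T_2$ is negligible. For any smooth function $G$,
integration by parts on $S$ gives
\begin{equation}\label{eq:cancel}
 \int_SG(v)\,\pt v=0,\qquad
 \frac12\int_SG(v)\,\pt|\nabla v|^2=\int_SG(v)\,\pt v\,\Delta_Sv=0 .
\end{equation}
The last equality uses $\Delta_Sv=-\lambda_3v$. Now
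$w\,\pt w=\pt\sigma-\nabla w\cdot\nabla\pt w$ and
$\int M(\sigma)\pt\sigma=0$. In the strip $\ph=\sqrt\eps\,s$,
\eqref{eq:reduced} gives
\[
 \nabla w\cdot\nabla\pt w=\eps^2\Big(U''(0)a''(0)s^2\,\pt v
 +\tfrac12\pt|\nabla v|^2+O(\sqrt\eps)\Big).
\]
After integration in $s$, both main terms vanish by \eqref{eq:cancel}.
So $T_2=O(\eps^{11/2})$.

Appendix~\ref{app:cubic} shows that the Taylor expansion of $T_1$ starts
with a cubic form $\mathcal C$, which involves only the layer
$\kappa\le|\ph|\le2\kappa$. By \eqref{eq:reduced} and
\eqref{eq:difference},
\[
 T_1(z)-T_1(z^0)=\eps^2D\mathcal C(av)[z-z^0]+O(\eps^{21/4}).
\]
The appendix also shows that only the degrees $j=2,4,6$ of $z-z^0$
contribute. For these degrees, let $b_j$ be the even function that solves
the homogeneous linearized problem for $\ph>0$, with $b_j'(0+)=-1$. By
\eqref{eq:difference}, \eqref{eq:delta}, and the Green function of the
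ordinary differential equation,
\[
 \eps^{-3}\Pi_j(z-z^0)\longrightarrow\tfrac{n-1}2\,b_j\,\Pi_jG(v)
 \quad\text{in $C^1$ on the layer}.
\]
With the constants $\beta_j$ of \eqref{eq:beta}, it follows that
\[
 T(v;g)-T(v;0)=-\eps^5\Big(n(n-1)\sum_{j=2,4,6}\beta_jI_j+o(1)\Big),\qquad
 I_j=\int_SG(v)\,\pt\Pi_j(v^2).
\]
Each of these estimates can be differentiated in $v$, by
Lemma~\ref{lem:reduction} and its proof.

Since $\Delta_S(v^2)=2|\nabla v|^2-2\lambda_3v^2$, \eqref{eq:cancel} gives
$\sum I_j=\sum\lambda_jI_j=0$. So $\sum\beta_jI_j$ equals
$(\lambda_2-\lambda_4)(\lambda_2-\lambda_6)I_2$ times the second divided
difference of the $\beta_j$ at $\lambda_2,\lambda_4,\lambda_6$. This
divided difference is nonzero by \eqref{eq:beta-limit}.
\end{proof}

\section{Selection of a degenerate cone}\label{sec:selection}

\subsection{A cubic with three positive critical values}
Put $\zeta=y_1+iy_2$ and $P=((n+1)|\zeta|^2-4)/(n-3)$. The reflection in
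$x_2$ splits $V$ into
\[
 V^+=\operatorname{span}(\operatorname{Re}\zeta^3,\,P\operatorname{Re}\zeta),
 \qquad
 V^-=\operatorname{span}(\operatorname{Im}\zeta^3,\,P\operatorname{Im}\zeta).
\]
Fix a small $t>0$ and put
$Y=\operatorname{Re}\zeta^3+tP\operatorname{Re}\zeta$. Let $X\in V^-$ be the
component of $P\operatorname{Im}\zeta$ orthogonal to $\pt Y$.

\begin{lemma}[Independent controls]\label{lem:controls}
There are points $p_1,p_2,p_3\in S$ with the following properties.
\begin{enumerate}
\item On $V^+$, evaluation at $p_1$ is independent of evaluation at $p_2$,
and also of evaluation at $p_3$.
\item The function $X$ vanishes at $p_1$ and $p_3$. Both $X$ and
$\pt\Pi_2(Y^2)$ are nonzero at $p_2$.
\item Let $P_0,\dots,P_l$ be smooth invariant functions on $S$, with $P_l$
even in $y_2$. If $\sum_{i\le l}\int_SG^{(i)}(Y)P_i=0$ for all
$G\in C_c^\infty(0,\infty)$, then $P_l$ vanishes at $p_1,p_2,p_3$.
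\end{enumerate}
\end{lemma}
\begin{proof}
On the circle $\zeta=\exp(i\theta)$ we have $Y=\cos3\theta+t\cos\theta$.
Its three maxima are nondegenerate maxima on $S$. They are the point $p_1$
at $\theta=0$, with value $1+t$, and a reflected pair $p_2,\bar p_2$ at
$\theta=\pm2\pi/3+O(t)$, with value $1-t/2+O(t^2)$. Its minima have
negative values. In the disc $|\zeta|<1$, the critical point equation is
$3\zeta^2=t\,(4/(n-3)+O(|\zeta|^2))$. It has exactly two solutions
$\pm\zeta_0$, which are real, nondegenerate, and of order $\sqrt t$. The
value at $-\zeta_0<0$ is small and positive, and the value at $\zeta_0$ is
its negative. Let $p_3$ lie over $-\zeta_0$.

The basis of $V^+$ takes the values $(1,1)$ at $p_1$ and
$(1,-\frac12)+O(t)$ at $p_2$. At $p_3$ its two values have opposite signs.
This proves (1). Since $\pt Y$ vanishes at critical points, $X$ agrees
there with $P\operatorname{Im}\zeta$. The function $\pt\Pi_2(Y^2)$ is a
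multiple of $\operatorname{Im}\zeta^2$, and it is nonzero because
\[
 \int_SY^2\operatorname{Re}\zeta^2=\frac t2\int_SP|\zeta|^6
 +\frac{t^2}4\int_SP^2|\zeta|^4>0 .
\]
Here $\int P|\zeta|^6>0$ follows from $\int P|\zeta|^2=0$ and the
monotonicity of $P$ in $|\zeta|$. This proves (2).

For (3), take $G(s)=\exp(iNs)\psi(s)$, where $\psi$ is a cutoff near one of
the three positive critical values. Apply stationary phase as
$N\to\infty$, on $S$ for the first two values and on the disc for the
third. The leading term is a nonzero multiple of $P_l(p_1)$,
$P_l(p_2)+P_l(\bar p_2)$, or $P_l(p_3)$, respectively.
\end{proof}

\subsection{From the limiting field to exact degeneracy}
Near the orbit of $Y$ we have $\pt v\ne0$. By \eqref{eq:reduced}, the
equation $\ip Q{\pt v}=0$ determines $\tilde\omega=\Omega(v)$. For this
value of $\tilde\omega$, put
\[
 z_v=z,\qquad Q_v=Q,\qquad \bX(v)=\eps^{-3}Q_v .
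\]
Use the coordinates $v=(Y+\xi+\alpha X)\circ R_\theta$, with $\xi\in V^+$
and $\alpha\in\R$. Let $\bX^\xi$ and $\bX^\alpha$ be the corresponding
components of $\bX$. They and $\Omega$ are independent of $\theta$. By
reflection symmetry, $\bX^\xi$ is even in $\alpha$, while $\bX^\alpha$ and
$\Omega$ are odd. As $\eps\to0$, the two components converge in $C^4$ to
those of $\mathbf r$.

\begin{proposition}[A neutral mode that turns the cone]\label{prop:cone}
There are $c_0,C_0>0$ such that, for every small $\eps$, there is a real
analytic $m$ with the following properties. It is a convolution of a
function \eqref{eq:layer} with a narrow Gaussian. It satisfies
\eqref{eq:coefficients}, and \eqref{eq:reduced} holds with four derivatives
in $v$. At $(\xi,\alpha)=(0,0)$,
\begin{equation}\label{eq:conditions}
 \bX=0,\qquad \ip{D_\xi\bX^\xi\,\xi'}{\xi'}\le-c_0|\xi'|^2,\qquad
 \partial_\alpha\bX^\alpha=0,\qquad \partial_\alpha\Omega\ne0 .
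\end{equation}
If $\xi_*(\alpha)=O(\alpha^2)$ solves $\bX^\xi=0$, then
\begin{equation}\label{eq:cubic}
 \bX^\alpha(\xi_*(\alpha),\alpha)=-c_3\alpha^3+O(\alpha^4),\qquad
 c_0\le c_3\le C_0 .
\end{equation}
\end{proposition}
\begin{proof}
We first arrange all the conditions except $\partial_\alpha\Omega\ne0$ for
the limiting field $\mathbf r$, using odd functions $G$. The contribution
of $G$ to the $i$th derivative of $\mathbf r$ at $Y$ consists of integrals
$\int G^{(i)}(Y)P_i$, where $P_i$ is a product of $i+1$ elements of $V$.
Extending $G\in C_c^\infty(0,\infty)$ oddly doubles each integral. So
Lemma~\ref{lem:controls}(3) restricts the linear relations among them.

By parts (1) and (3) of that lemma, $G\mapsto\Pi_3G(Y)$ maps onto $V^+$.
Choose $G$ so that $\mathbf r(Y)=0$.

Next consider increments with $\Pi_3G(Y)=0$. Each changes the derivative of
$\mathbf r$ by the quadratic form $v\mapsto c_1\int G'(Y)v^2$ on
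$V^+\oplus\R X$. By (3) and duality, the forms obtained in this way include
\[
 v(p_1)^2,\qquad v(p_2)^2+v(\bar p_2)^2,\qquad v(p_3)^2 .
\]
A multiple of the second form makes $\partial_\alpha\mathbf r^\alpha$
vanish. The other two vanish on $X$, and their sum is positive definite on
$V^+$. A large negative multiple of this sum gives the inequality in
\eqref{eq:conditions}.

By (2) and (3), some increment has $\int G'''(Y)X^4\ne0$ and leaves the
derivatives of $\mathbf r$ at $Y$ of order at most two unchanged. It
changes $c_3$ by a nonzero multiple of this integral. So we can make $c_3$
positive. Call the resulting odd function $G_*$.

The first two steps also give odd functions $G_1,G_2,G_3$ on which the map
$G\mapsto(\Pi_3G(Y),\int G'(Y)X^2)$ is an isomorphism onto $V^+\times\R$.
Finally, the derivative
\[
 \ell(G)=\frac{\mathrm d}{\mathrm d\alpha}\Big|_{\alpha=0}
 \int_SG(v)\,\pt\Pi_2(v^2),\qquad v=Y+\alpha X,
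\]
has the top-order term $\int G'(Y)X\,\pt\Pi_2(Y^2)$. By (2) and (3), there
is an even function $G_0$ with $\ell(G_0)\ne0$. Parity gives $\ell(G)=0$
for odd $G$.

Realize these five functions through \eqref{eq:layer}, and take
\[
 G=G_*+\iota G_0+\sum_{i=1}^3s_iG_i,\qquad \iota\in\{0,1\}.
\]
The limit $\mathbf r$ does not depend on $\iota$. For each $\iota$ and
small $\eps$, the implicit function theorem gives $s_i=o(1)$ such that
$\bX(Y)=0$ and $\partial_\alpha\bX^\alpha=0$ at $Y$. The two open
conditions persist with uniform constants.

Suppose that $\partial_\alpha\Omega=0$ at $Y$ for both values of $\iota$.
Since $\bX\perp\pt v$, the conditions just imposed give $D\bX(Y)X=0$. Also
$\Omega(Y)=0$. So the solution of \eqref{eq:static} with $\tilde\omega=0$
has $Q=0$ and $\partial_\alpha Q=0$ at $Y$. The identity $T=\ip Q\Xi$ gives
$\partial_\alpha T=0$ at $Y$ for both values of $\iota$. Subtracting the
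two instances of \eqref{eq:torque} yields $c_2\ell(G_0)=o(1)$, a
contradiction. Fix a value of $\iota$ for which
$\partial_\alpha\Omega\ne0$.

Now keep $\eps$ fixed and convolve $m$ with a Gaussian. As its width tends
to zero, $m$ converges with all derivatives. The solution of
\eqref{eq:static} depends continuously on $m$, together with its parameter
derivatives. So the estimates and open conditions persist. A further small
change of $s_1,s_2,s_3$ restores the three equalities.
\end{proof}

Since $Q_Y=0$ and $\Omega(Y)=0$, the profile $z_Y$ defines a homogeneous
solution of \eqref{eq:EL}. We call it $W$.

\section{From the reduced field to a slowly turning solution}\label{sec:slow}

\begin{proposition}[An exact solution with divergent angle]\label{prop:slow}
For small $\eps$ and $m$ as in Proposition~\ref{prop:cone}, the equation
$\cP[z]=0$ has a solution for $\tau\ge3$ with $\norm z_\tau=O(\eps)$. There
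is a $C^1$ function $\theta(\tau)$ such that, for large $\tau$,
\[
 \norm{z(\tau)-z_Y\circ R_{\theta(\tau)}}_{C^2}\le C_\eps\tau^{-1/2},\qquad
 C_\eps^{-1}\tau^{-1/2}\le|\theta'(\tau)|\le C_\eps\tau^{-1/2}.
\]
\end{proposition}
\begin{proof}
We look for a solution of the form
\begin{equation}\label{eq:ansatz}
 z(\tau)=z_{v(\tau)}+\hat z(\tau),\qquad
 v'=\eps^2\Omega(v)\,\pt v+\eps^{-1}Q,\qquad Q=Q_v+h .
\end{equation}
The unknowns are $h$ and $\hat z$. Put $t=t_*+\eps^2\max(\tau,0)$, where
$t_*$ is large and independent of $\eps$. Let $\mathcal K$ be the set of
pairs on the whole cylinder with
$\norm{(h,\hat z)}_\tau\le\eps^{7/2}t^{-3/2}$ for all $\tau$.

Given such a pair, solve the equation for $v$ on $\tau\ge0$. Start from
$\theta=0$, $\alpha=(2c_3t_*)^{-1/2}$, and $\xi=\xi_*(\alpha)$. Put
$\bar\xi=\xi-\xi_*(\alpha)$. By \eqref{eq:conditions}, \eqref{eq:cubic},
and parity in $\alpha$,
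\begin{align*}
 \frac{\mathrm d\alpha}{\mathrm dt}&=-c_3\alpha^3
 +O\big(\alpha^4+|\alpha||\bar\xi|+\eps^{1/2}t^{-3/2}\big),\\
 \frac{\mathrm d|\bar\xi|}{\mathrm dt}&\le-\frac{c_0}2|\bar\xi|
 +O\big(\alpha^4+\eps^{1/2}t^{-3/2}\big)
\end{align*}
near the origin. For large $t_*$ and small $\eps$, these estimates point
strictly inward on the boundary of the region
\begin{equation}\label{eq:region}
 \alpha>0,\qquad \tfrac14\le c_3t\alpha^2\le1,\qquad |\bar\xi|\le t^{-3/2}.
\end{equation}
So $v$ exists for all $\tau\ge0$ and stays in this region. There
$|\bX(v)|\le Ct^{-3/2}$, because $\bX\perp\pt v$ is determined by
$\bX^\xi$ and $\bX^\alpha$. Equivariance gives
$(Q_v)'=\eps^2\Omega\,\pt Q_v+\eps^2D\bX(v)Q$. Differentiating once more,
we obtain
\begin{equation}\label{eq:Qbounds}
 \norm Q_\tau\le C\eps^3t^{-3/2},\qquad
 \norm{(Q_v)'}_{C^1[\tau-1,\tau+1]}\le C\eps^5t^{-3/2}\qquad(\tau\ge1).
\end{equation}

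We next estimate $\cP[z]$. Put $\omega=\eps^2\Omega(v)$. Equivariance gives
$\pt z_v=D_vz_v[\pt v]$, and $D_vz_v=\eps a+O(\eps^2)$ by
\eqref{eq:reduced}. Differentiating \eqref{eq:ansatz} twice shows that
\[
 (z,z_\tau,z_{\tau\tau})=(z_v,\ \omega\pt z_v,\ \omega^2\pt^2z_v)
 +(\hat z,\ aQ+\hat z_\tau,\ aQ'+\hat z_{\tau\tau})+O(\eps\norm Q_\tau).
\]
On the first triple, $\cP$ equals $(kQ_v,0)$ by \eqref{eq:static}. On the
second, $\bL$ equals $\cB(Q,\hat z)$. By \eqref{eq:k} and
\eqref{eq:Qbounds}, $\cB(Q_v,0)=-(kQ_v,0)+O(\eps^5t^{-3/2})$. The mean
value theorem and \eqref{eq:coefficients} now give
\[
 \cP[z]=\cB(h,\hat z)+\mathcal N(h,\hat z),\qquad
 \norm{\mathcal N}_\tau\le C\eps^4t^{-3/2}\qquad(\tau\ge1).
\]

Let $\psi(\tau)$ be a smooth cutoff, zero for $\tau\le2$ and one for
$\tau\ge3$. By Lemma~\ref{lem:inverse}, the map
$(h,\hat z)\mapsto-\mathcal S(\psi\mathcal N)$ takes $\mathcal K$ into
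itself for small $\eps$. The set $\mathcal K$ is convex and compact in
$C^1_{\rm loc}\times C^2_{\rm loc}$, and the map is continuous in this
topology. The Schauder--Tychonoff theorem gives a fixed point. For it,
$\cP[z]=0$ when $\tau\ge3$.

The first estimate in the statement follows from \eqref{eq:region}. Since
$\Omega$ is odd in $\alpha$, we also have
\[
 \frac{\mathrm d\theta}{\mathrm dt}=\Omega+O(t^{-3/2})
 =\partial_\alpha\Omega(Y)\,\alpha+O(t^{-3/2}).
\]
The coefficient is nonzero, and $\alpha$ is comparable to $t^{-1/2}$. This
proves the second estimate.
\end{proof}

\section{From closeness to minimality}\label{sec:minimality}

In this section $C$ is independent of $n$, and competitors have no
symmetry. Let $u$ solve \eqref{eq:EL} in $B_2\setminus\{0\}$, with $u$ of
class $C^2$ up to the free boundary. Put $D=\{u>0\}$, let $N$ be its outer
normal, and put
\[
 s_*=\sqrt{2\sigma_*},\qquad \Phi(s)=sF'(s)-F(s),\qquad \Lambda=\Phi(s_*).
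\]
Assume $|m-1|\le\frac1{10}$ and $F''\ge\frac12$. We use three further
conditions.
\begin{enumerate}[label=(\alph*)]
\item In $D$ we have $u\le2r$, $|\nabla u|\le C\sqrt n$, and
$x\cdot\nabla u\ge-r/n$. On $\partial D$ we have $|x\cdot N|\le r/n$ and
$s_*\ge\sqrt n/C$.
\item In $D$ we have $n\le C(|\nabla u|^2+nu^2/r^2)$ and
$\Lambda-\Phi(|\nabla u|)\le Cnu/r$.
\item The outer normal segments of length $r/(C\sqrt n)$ from
$\partial D\cap B_1\setminus\{0\}$ are disjoint and do not meet $D$. The
absolute values of the principal curvatures have sum at most $C\sqrt n/r$.
\end{enumerate}

\begin{lemma}[A minimality criterion in large dimension]\label{lem:minimal}
If $n$ is large in terms of $C$, then $u$ is a minimizer in $B_1$.
\end{lemma}
\begin{proof}
Let $\tilde u=u+\psi\ge0$ with $\psi\in H^1_0(B_1)$. Put
$Z=D\cap\{\tilde u=0\}$ and $k_*=F'(s_*)$, and define
\[
 \mathcal E=\int_{D\setminus Z}|\nabla\psi|^2,\qquad
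 \mathcal H=\int_D\frac{\psi^2}{r^2},\qquad
 \mathcal T=k_*\int_{\partial D}\frac{\psi^2}r+\int_Z\frac{u|\nabla u|^2}r .
\]
The flux $\mathbf j=m\nabla u$ is divergence free in $D$, and
$\mathbf j\cdot N=-k_*$. The origin contributes nothing to the integrations
by parts below, since $\psi/r\in L^2$. Almost everywhere on $Z$ we have
$\psi=-u$ and $\nabla\psi=-\nabla u$.

Integrating $\dv(\psi^2\mathbf j/r)$ over $D$ gives
\[
 \mathcal T\le C\sqrt n\,\big(\sqrt{\mathcal H\mathcal E}+\mathcal H\big).
\]
By (a) and (b), $n\int_Zu/r\le C(\mathcal T+n\mathcal H)$. Integrating
$\dv(\psi^2x/r^2)$ over $D$ and using (a), we get
\[
 (n-2)\mathcal H\le\frac1n\int_{\partial D}\frac{\psi^2}r+\frac2n\int_Z\frac ur
 +2\sqrt{\mathcal H\mathcal E}
 \le\frac Cn(\mathcal T+\mathcal H)+2\sqrt{\mathcal H\mathcal E}.
\]
For large $n$ these inequalities give
\begin{equation}\label{eq:hardy}
 \mathcal H\le Cn^{-2}\mathcal E,\qquad \mathcal T\le Cn^{-1/2}\mathcal E .
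\end{equation}

Expand the energy in $D$ about $\nabla u$. The linear term integrates to
$-k_*\int_{\partial D}\psi$. The remainder is at least $|\nabla\psi|^2/4$
off $Z$, and equals $\Phi(|\nabla u|)$ on $Z$. Thus the energy of
$\tilde u$ exceeds that of $u$ by at least
\begin{equation}\label{eq:excess}
 \frac14\mathcal E-\int_Z\big(\Lambda-\Phi(|\nabla u|)\big)
 +\Big[\int_{D^c}\big(F(|\nabla\tilde u|)+\Lambda\one_{\{\tilde u>0\}}\big)
 -k_*\int_{\partial D}\psi\Big].
\end{equation}
By (b), the integral over $Z$ is at most $C(\mathcal T+n\mathcal H)$.

To estimate the bracket, follow the normal ray from a point of $\partial D$
at which $\tilde u=\psi=b$. Put $l=k_*b/\Lambda$, so that
$l\le Cb/\sqrt n$. The one-dimensional energy of $\tilde u$ on the initial
segment of length $l$ is at least $k_*b$. If $\tilde u$ stays positive,
this follows from $\Lambda l=k_*b$. If it reaches zero, it follows from
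$F(s)+\Lambda\ge k_*s$. By (c), when $C\sqrt n\,l\le r$ the segment lies in
the tubular neighborhood, and the Jacobian on it is at least
$1-C\sqrt n\,l/r$. So the ray contributes at least
$k_*b(1-C\sqrt n\,l/r)$. For larger $l$ this number is negative, and the
bound is trivial. The bracket is therefore at least
$-Ck_*\int_{\partial D}\psi^2/r\ge-C\mathcal T$.

By \eqref{eq:hardy}, the quantity \eqref{eq:excess} is at least
$(\frac14-Cn^{-1/2})\mathcal E\ge0$.
\end{proof}

\begin{lemma}[The criterion holds near the harmonic cone]\label{lem:near}
For large $n$, conditions \textup{(a)--(c)} hold with an absolute constant
for $W$ and for the solution of Proposition~\ref{prop:slow}, provided that
$\kappa$, then $\eps$, and then the width of the Gaussian are small enough.
\end{lemma}
\begin{proof}
Consider first $rU_0$ with $F(s)=s^2/2$. The limit in
Lemma~\ref{lem:harmonic}(1) gives (a) and the first inequality in (b). It
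also gives $|D^2u|\le Cn/r$. The second inequality in (b) follows from
$\sigma_0'=U_0'(U_0+U_0'')$ and $|U_0+U_0''|\le Cn$. The zero set consists
of two convex circular cones. Their nonzero principal curvatures equal
$r^{-1}\tan\ph_0\le C/(r\sqrt n)$, which gives (c).

Now fix $n$. On every dyadic annulus, after rescaling, our solutions and
their free boundaries converge uniformly in $C^2$ to those of $rU_0$.
Moreover $m\to1$ uniformly, and $m'\to0$ on a fixed neighborhood of
$\sigma_*$. So (a), (c), and the first inequality in (b) persist with a
larger absolute constant. The second inequality in (b) persists away from
the free boundary by uniform convergence. Near the free boundary its left
side is at most $Cn^{3/2}r^{-1}\operatorname{dist}(x,\partial D)$, while
$u\ge C^{-1}\sqrt n\operatorname{dist}(x,\partial D)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:completion}

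\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $n_0$ so that Lemmas~\ref{lem:harmonic}, \ref{lem:minimal}, and
\ref{lem:near} apply, and fix $n\ge n_0$. Choose $\kappa$ and then $\eps$
small, and take $m$ from Proposition~\ref{prop:cone}. Put
$F(s)=\int_0^{s^2/2}m$. This function is even and real analytic, with
$F'(s)=sm$ and $F''=m+2\sigma m'$. Before the convolution,
$|m-1|\le C\kappa+o(1)$ as $\eps\to0$, and $m'$ has compact support with
$m'\ge-C\eps^{3/2}$. After it, $m'$ has Gaussian decay. This gives (1), and
also the bounds on $m$ and $F''$ assumed in Section~\ref{sec:minimality}.

Let $u=rw$, where $w$ is given by \eqref{eq:flatten} and
Proposition~\ref{prop:slow}, and extend $u$ by zero outside the deformed
band. After a dilation, $u$ is defined in $B_2$. By
Lemmas~\ref{lem:minimal} and \ref{lem:near}, $u$ and $W$ are minimizers in
$B_1$. By homogeneity, $W$ minimizes in every ball. Both free boundaries
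are $C^{2,1/2}$ away from the origin, and hence smooth there \cite{KN}.

The cones $W\circ R_\theta$, $0\le\theta<2\pi$, are distinct because
$\Pi z_Y=\eps Y$ and $Y$ has a nonzero component of frequency one. The
upper half of the free boundary of $W$ is
\[
 \ph=\ph_0-\eps\,\frac{a(\ph_0)}{U'(\ph_0)}\,Y+O(\eps^2),
\]
which is not invariant under all $R_\theta$. This proves (2).

Regard the angle in Proposition~\ref{prop:slow} as a function of $r$. Its
$\tau$-derivative has a fixed sign for large $\tau$, and integration gives
the bounds on $|\theta(r)|$. For $|x|\le1$, the angles at the radii $r$ and
$r|x|$ differ by at most $C|\log r|^{-1/2}\,\big|\log|x|\big|$. Since
$|x|\log|x|$ is bounded, the first estimate in \eqref{eq:main} follows. The
same argument applies on every fixed ball. So every blow-up is one of the
cones $W\circ R_\theta$. The continuous function $\theta(r)$ is unbounded
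as $r\to0$, so each of these cones occurs. This proves (3) and (4).

Finally, replace $F(s)$ by $F(\sqrt\Lambda\,s)/\Lambda$, and divide $u$ and
$W$ by $\sqrt\Lambda$. This makes the coefficient of $\one_{\{u>0\}}$ equal
to one and preserves (1)--(4).
\end{proof}

\appendix

\section{A finite calculation for the cubic torque}\label{app:cubic}

We expand the functional $T_1$ in \eqref{eq:T1} and show that its
coefficients $\beta_j$ are not affine in $\lambda_j$.

\paragraph{Cancellation through second order.}
For $w=U+z$ we have $\sigma=\sigma_0+\sigma_1+\sigma_2$, where
\[
 \sigma_1=Uz+U'z_\ph,\qquad
 \sigma_2=\tfrac12\big(z^2+z_\ph^2+\sec^2\ph\,|\nabla_Sz|^2\big).
\]
Put $\bar U=U-(q/p)U'=U\mu/p$. The term of order zero in the bracket of
\eqref{eq:T1} depends only on $\ph$. The term of order one is
\[
 m_1\bar U\sigma_1-\tfrac qp\mu z_\ph=m_1\bar UUz .
\]
Both integrate to zero against $\pt z$ on $S$. So the expansion of $T_1$
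starts with
\[
 \mathcal C(z)=n\int e\Big[m_1\bar U\sigma_2+\tfrac12m_2\bar U\sigma_1^2
 +m_1\sigma_1\big(z-\tfrac qpz_\ph\big)\Big]\pt z .
\]

\paragraph{Angular integrals.}
Differentiate at $av$ in the direction $b(\ph)Z(y)$, where $Z$ has degree
$j$. Put
\[
 I=\int_Sv^2\,\pt Z,\qquad \mathcal W=a'b-ab',\qquad \bar a=Ua+U'a' .
\]
Then $\int_SvZ\,\pt v=-I/2$. Consider two linear expressions
$\ell_i=g_iz+h_iz_\ph$, with $g_i,h_i$ depending on $\ph$, and write
$\ell_i(a)=g_ia+h_ia'$. The derivative of $\int_S\ell_1\ell_2\,\pt z$ is
\[
 \tfrac12I\,\mathcal W\,\big(\ell_1(a)h_2+\ell_2(a)h_1\big).
\]
For eigenfunctions $f_1,f_2,f_3$ on $S$ with eigenvalues
$\nu_1,\nu_2,\nu_3$, we have
$\int f_3\nabla f_1\cdot\nabla f_2=\frac12(\nu_1+\nu_2-\nu_3)\int f_1f_2f_3$.
So the derivative of $\int_S|\nabla_Sz|^2\pt z$ is
$(\lambda_3-\lambda_j)a^2b\,I$. Every term contains the factor $I$, which
vanishes unless $j=2,4,6$. For $b=b_j$ we obtain
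\begin{equation}\label{eq:beta}
 \begin{gathered}
 D\mathcal C(av)[b_jZ]=2n\beta_jI,\qquad
 \beta_j=\int_0^{\ph_0}\rho e\Big[\tfrac12(\lambda_3-\lambda_j)m_1\bar Ua^2b_j\sec^2\ph
 +\mathcal W\,\Gamma\Big]\dd\ph,\\
 \Gamma=\tfrac12m_2\bar U\bar aU'
 +\tfrac12m_1\Big[\bar Ua'+\big(a-\tfrac qpa'\big)U'-\tfrac qp\bar a\Big].
 \end{gathered}
\end{equation}
The function $\Gamma$ is independent of $j$.

\paragraph{The thin-layer limit.}
The equations for $a$ and $b_j$ give
\[
 (\rho\,e\,p\,\mathcal W)'=(\lambda_3-\lambda_j)\rho\,e\,\mu\,ab_j\sec^2\ph,
 \qquad \mathcal W(0+)=1 .
\]
By \eqref{eq:defect}, $b_j(0)\to1/(K(\lambda_j)-K(\lambda_3))$ as
$\kappa\to0$. The derivatives $a'$ and $b_j'$ stay bounded. So in the layer
\[
 \mathcal W=(\rho\,e\,p)^{-1}+(\lambda_3-\lambda_j)b_j(0)\,\ph\,(1+O(\kappa)).
\]
The first term contributes to $\beta_j$ a constant $C_\kappa$ that is
independent of $j$. Since $m_2U'=m_1'/(U+U'')$, \eqref{eq:m1} gives
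\[
 \Gamma=-\frac{m_1'}{2(n-2)}+O(\kappa^{-1}),\qquad
 \int_0^{\ph_0}\ph\,\Gamma\dd\ph=\frac A{2(n-2)}+O(\kappa).
\]
The first term in the integrand of \eqref{eq:beta} contributes
$(\lambda_3-\lambda_j)b_j(0)(A/2+O(\kappa))$. Adding the contributions and
using $(n-1)A\to K(\lambda_3)$, we find
\begin{equation}\label{eq:beta-limit}
 \beta_j-C_\kappa\longrightarrow-\frac{K(\lambda_3)}{2(n-2)}\,\Theta(\lambda_j),
 \qquad j=2,4,6 .
\end{equation}
By Lemma~\ref{lem:harmonic}, $K(\lambda_3)>0$ and $\Theta$ is strictly
concave. So the second divided difference of the $\beta_j$ is nonzero for
small $\kappa$, as used in Lemma~\ref{lem:torque}.

\begingroup
\small\raggedright
\endgroup

\end{document}
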